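\documentclass{amsart}
\usepackage{amssymb,amsfonts}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\mathrm{Hess}\,}
\DeclareMathOperator{\av}{av}

\title{Simply connected neighborhoods in Ricci limit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a limit of manifolds with Ricci bounded covering geometry is locally simply connected: for each point $x$ and all small $t$, some simply connected open set lies between $B_t(x)$ and $B_{t+o(t)}(x)$. The same holds at every point of a non-collapsing Ricci limit space, and at almost every point of an arbitrary one. The main tool is a conformal change of metric under which locally minimizing geodesics cannot turn back. We also construct collapsing examples in which the $1$-contractibility radius at a point tends to zero arbitrarily slowly.
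\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the local fundamental group of Ricci limit spaces. Throughout, $(M_i,p_i)$ is a sequence of Riemannian $n$-manifolds, $n\ge2$, with pointed Gromov-Hausdorff limit $(X,p)$, and $X$ is not a point. We assume that
\begin{equation}\label{H}
\begin{gathered}
B_4(p_i)\text{ misses }\partial M_i\text{ and has compact closure,}\\
\Ric\ge-(n-1)\text{ on }B_4(p_i).
\end{gathered}
\end{equation}
The particular constants $4$ and $-(n-1)$ play no role. The $1$-contractibility radius $\rho(t,x)$ is the infimum of all $\rho\ge t$ such that every loop in $B_t(x)$ contracts in $B_\rho(x)$. The rewinding volume $\widetilde{Vol}(B_r(p_i))$ is the volume of the $r/4$-ball about a lift of $p_i$ in the universal cover of $B_r(p_i)$.

Pan and Wei showed that $\rho(t,x)/t\to1$ as $t\to0$ in a non-collapsing limit \cite{PanWei}. Under a lower bound on $\widetilde{Vol}(B_4(p_i))$, Pan and Wang obtained $\rho(t,x)\to0$ for $x\in B_{1/800}(p)$ \cite[Theorem 1.1]{PanWang}. Wang then proved $\rho(t,x)\to0$ in all Ricci limit spaces and RCD spaces \cite{Wang1,Wang2}. These theorems contract the loops of a ball inside a larger ball. The larger ball may carry new loops, so they do not produce a simply connected neighborhood. Such neighborhoods are available where $X$ is known to be a manifold, for example at regular points of non-collapsing limits \cite{CC97} and in non-collapsing limits of dimension three \cite{ST}; see also \cite{BD} for two-dimensional collapsed spaces.

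Our main result provides them at every point, and they are almost balls.

\begin{thm}\label{main}
Assume \eqref{H} and $\widetilde{Vol}(B_4(p_i))\ge v>0$. Let $x\in B_4(p)$ and $\epsilon>0$. Then for every sufficiently small $t>0$ there is a simply connected open set $U$ with
$$B_t(x)\subset U\subset B_{(1+\epsilon)t}(x).$$
In particular, $\lim_{t\to0}\rho(t,x)/t=1$.
\end{thm}

The proof has two independent parts. We call $x$ a \emph{polar point} if, in every tangent cone $(C,o)$ at $x$, each point lies on a ray starting from $o$.

\begin{thm}\label{polar}
Assume only \eqref{H}. The conclusion of Theorem \ref{main} holds at every polar point $x\in B_4(p)$.
\end{thm}

\begin{thm}\label{cone}
Under the assumptions of Theorem \ref{main}, every tangent cone at $x\in B_4(p)$ is a metric cone with vertex at its base point. In particular, $x$ is polar.
\end{thm}

By \cite{CC97}, tangent cones of non-collapsing limits are metric cones, and in any Ricci limit space the regular points have full renormalized limit measure. This gives the following.

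\begin{cor}
Let $X$ be a limit of complete $n$-manifolds $M_i$ with $\Ric\ge-(n-1)$.\\
(1) Suppose that $X$ is non-collapsing, or that there are $r,v>0$ with $\widetilde{Vol}(B_r(z))\ge v$ for all $i$ and $z\in M_i$. Then the topology of $X$ has a basis of simply connected open sets.\\
(2) In general, every regular point $x$, and hence almost every point, has a basis of simply connected open neighborhoods and satisfies $\rho(t,x)/t\to1$.
\end{cor}

It is natural to ask whether Theorem \ref{main} holds at all points without a volume condition, as Wang's theorem does. It does not, and no weaker rate holds either.

\begin{thm}\label{example}
Let $\omega$ be a positive function with $\lim_{t\to0}\omega(t)=0$. There are a compact limit $X$ of closed $10$-manifolds with $\Ric>0$, and a point $x\in X$, such that $\rho(t,x)\ge\omega(t)$ for all sufficiently small $t$.
\end{thm}

Thus $\rho(t,x)\to0$ is the best possible bound for general Ricci limit spaces, while a rewinding volume bound gives the smallest possible asymptotic value, $\rho(t,x)\sim t$. We do not decide whether a non-polar point must have small simply connected neighborhoods of uncontrolled shape.

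We describe the idea behind Theorem \ref{polar}. As in Sormani's work \cite{Sormani}, a new generator of the fundamental group of a ball is represented by a geodesic that runs outwards and turns back at its midpoint. The excess estimate rules this out only if there is room between the midpoint and the boundary of the ball. We instead measure length in a conformal metric built from $1-|\nabla u|^2$, where $u$ is a smoothing of the distance function. The Bochner formula then puts $|\Hess u|^2$ into the second variation of length. As a result, $u$ is almost convex along the geodesic, however close the geodesic comes to the boundary.

Section 2 collects the results that we quote. In Section 3 we construct the conformal metric, and in Section 4 we prove Theorem \ref{polar}. Theorem \ref{cone}, and with it Theorem \ref{main}, is proved in Section 5. Section 6 contains the examples.

\tableofcontents

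\section{Preliminaries}

\subsection{Small loops}

After changing the base point and rescaling, \cite[Theorem A]{Wang1} reads as follows.

\begin{thm}\cite{Wang1}\label{wang}
Under \eqref{H}, $\lim_{t\to0}\rho(t,x)=0$ for all $x\in B_4(p)$.
\end{thm}

It allows us to transfer homotopies to the limit in the usual way; compare \cite{PanWei,Wang1}.

\begin{lem}\label{transfer}
Let $Z\subset W\subset B_4(p)$, with $Z$ compact and $W$ open. Let $Z_i\subset M_i$ lie within distance $o(1)$ of $Z$. Suppose that loops $c_i$ converge uniformly to a loop $c$, and that $c_i$ is freely homotopic in $Z_i$ to $c_i'$. Then for large $i$, $c$ is freely homotopic in $W$ to a loop that is $o(1)$-close to $c_i'$.
\end{lem}

\begin{proof}
By Theorem \ref{wang} and compactness, there is $\tau>0$ such that for every $z\in Z$, all loops in $B_\tau(z)$ contract in $W$. Triangulate the domain of the $i$-th homotopy so that the images of the triangles have diameter $o(1)$. Map the first boundary circle by $c$. Map the other vertices to points of $Z$ that are $o(1)$-close to their images in $M_i$, and the other edges to minimal geodesics. For large $i$, the boundary of each triangle is mapped into some $B_\tau(z)$, so the map extends over the triangles.
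\end{proof}

\subsection{Conformal changes}

The next computation is classical; see \cite{FC,ShenYe}.

\begin{lem}\label{stability}
Let $\gamma$ be a geodesic of $g'=e^{2\psi}g$ with nonnegative second variation, parametrized by $g$-arclength $s$. Then $\nabla_{\dot\gamma}\dot\gamma=(\nabla\psi)^\perp$, and every compactly supported Lipschitz function $\zeta(s)$ satisfies
$$\int\zeta^2\big(\Ric(\dot\gamma,\dot\gamma)-\Delta\psi\big)\,ds\le2n\int(\zeta_s^2+\zeta^2\psi_s^2)\,ds .$$
Here all quantities refer to $g$.
\end{lem}

\begin{proof}
The first identity is the Euler-Lagrange equation of $\int e^\psi ds$. It gives $\Hess\psi(\dot\gamma,\dot\gamma)=\psi_{ss}-|(\nabla\psi)^\perp|^2$. Substituting this into
\begin{equation}\label{confric}
\Ric'=\Ric-(n-2)(\Hess\psi-d\psi^2)-\big(\Delta\psi+(n-2)|\nabla\psi|^2\big)g,
\end{equation}
we get $\Ric'(\dot\gamma,\dot\gamma)=\Ric(\dot\gamma,\dot\gamma)-\Delta\psi-(n-2)\psi_{ss}$. The traced second variation inequality is
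$$\int e^{-\psi}\big((n-1)\phi_s^2-\phi^2\Ric'(\dot\gamma,\dot\gamma)\big)\,ds\ge0 .$$
Take $\phi=e^{\psi/2}\zeta$ and integrate by parts. The left side in the lemma is then at most
$$\int\Big((n-1)\zeta_s^2+(3-n)\zeta\zeta_s\psi_s+\tfrac{n-1}4\zeta^2\psi_s^2\Big)ds,$$
which is bounded by the right side.
\end{proof}

We also need the smooth case of the time change formula \cite[Theorem 1.1]{HanSturm}. If $\Ric_g\ge k$, then the metric $e^{2w}g$ with the measure $e^{2w}\mathrm{vol}_g$ has $(n+1)$-dimensional Bakry-\'Emery curvature at least
\begin{equation}\label{timechange}
e^{-2w}\big(k-\Delta w-(n-1)(n-2)|\nabla w|^2\big).
\end{equation}

\subsection{Isometries and tangent cones}

The isometry group of an $\mathrm{RCD}(K,N)$ space, $N<\infty$, is a Lie group \cite{GS,Sosa}. Geodesics in such a space do not branch \cite{Deng}, so an isometry that fixes a ball pointwise is the identity.

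For non-collapsing limits we use three local results of \cite{CC96,CC97}: volume converges, balls of almost Euclidean volume are almost Euclidean, and tangent cones are metric cones. Such a tangent cone splits as $\mathbb R^k\times C(Z)$, where $C(Z)$ contains no line. Its isometries preserve the splitting and fix the vertex of $C(Z)$.

\section{Construction of a conformal metric}

In this section $C$ denotes constants that depend only on $n$. We write $d_x=d(x,\cdot)$, and $\av_B$ is the average over $B$.

\begin{prop}\label{smooth}
There are $C_0(n)$ and $R_0(n)$ such that the following holds for $R\ge R_0$. Let $B_{10R}(x)$ be a relatively compact ball in the interior of an $n$-manifold $(M,g)$, with $\Ric\ge-R^{-2}$ on it. Suppose that for every $y\in B_{2R}(x)$ there is a point $z$ with
\begin{equation}\label{extend}
R\le d(y,z)\le2R,\qquad d(x,y)+d(y,z)-d(x,z)\le1/R .
\end{equation}
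Then there is a function $h$ on $B_{3R/2}(x)$ such that\\
(1) $|h-\max\{d_x,R/4\}|\le C_0$;\\
(2) $|h(y)-h(y')|\le C_0\,d(y,y')^{1/2}$ whenever $d(y,y')\le1$;\\
(3) for $R\le a\le5R/4$, the set $U_a=\{h<a\}$ is connected and contains $B_{R/2}(x)$, and $\pi_1(B_{R/2}(x),x)\to\pi_1(U_a,x)$ is onto.
\end{prop}

The proof occupies the rest of this section. We always assume that $R$ is large in terms of $n$.

\subsection{Smoothing the distance function}

Choose a smooth domain $\Omega$ with $B_{3R}(x)\subset\Omega\subset B_{4R}(x)$. Choose a smooth function $f$ on $\bar\Omega$ with $|\nabla f|\le1$ and $|f-d_x|\le1/R$. Let $u$ solve
$$u-\Delta u=f\ \text{ in }\Omega,\qquad u=f\ \text{ on }\partial\Omega .$$
The maximum principle gives $|u|\le5R$. Put
$$\theta=1-2R^{-2},\quad q=\theta|\nabla u|^2-1,\quad V=2-Rq,\quad A=\{R/8<d_x<2R\}.$$

\begin{lem}\label{estimates}
(1) $|u-d_x|+|\Delta u|\le C/R$ on $A$.\\
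(2) On $B_{2R}(x)$ we have $|\nabla u|\le2$, $V\ge1$ and $\Delta V\le V-R|\Hess u|^2$.\\
(3) $\av_{B_{10}(y)}V\le C$ whenever $B_{30}(y)\subset A$.
\end{lem}

\begin{proof}
We begin with a local maximum principle. Let $y\in B_{2R}(x)$ and $r=R/20$. Suppose that $\phi$ is continuous on $\bar B_r(y)$, that $\phi\le CR^2$, and that $\Delta\phi\ge\phi/2$ in the barrier sense wherever $\phi>0$. Then
\begin{equation}\label{local}
\phi(y)\le1/R .
\end{equation}
Indeed, Laplacian comparison gives $\Delta d_y\le C/d_y$, so $b=\cosh(cd_y)$ satisfies $\Delta b\le b/2$ for some $c(n)>0$. Hence $\phi-CR^2b/\cosh(cr)$ has no positive maximum, and \eqref{local} follows.

(1) Let $y\in A$ and take $z$ as in \eqref{extend}. Put $b_z=d(x,z)-d_z$. Then $b_z\le d_x$ everywhere, and $b_z(y)\ge d_x(y)-1/R$. On $B_r(y)$ we have $\Delta d_x\le C/R$ and $\Delta b_z\ge-C/R$. Since $\Delta u=u-f$, both
$$\phi=u-d_x-\frac{C+1}R\qquad\text{and}\qquad\phi=b_z-u-\frac{C+1}R$$
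satisfy $\Delta\phi\ge\phi$. Now \eqref{local} bounds $|u-d_x|(y)$, and therefore also $|\Delta u|(y)$.

(2) The Bochner formula and $2\langle\nabla u,\nabla f\rangle\le|\nabla u|^2+1$ give $\Delta|\nabla u|^2\ge2|\Hess u|^2+q$. Thus
\begin{equation}\label{bochner}
\Delta q\ge|\Hess u|^2+\theta q .
\end{equation}
In particular, $\max\{q,0\}$ is subharmonic. As $|u|+|\Delta u|\le CR$, the Caccioppoli inequality gives $\av_{B_1(y)}|\nabla u|^2\le CR^2$ for $y\in B_{5R/2}(x)$. The mean value inequality for nonnegative subharmonic functions \cite{LiSchoen} then gives $q\le CR^2$ on $B_{5R/2}(x)$. By \eqref{local}, $q\le1/R$ on $B_{2R}(x)$. This proves $|\nabla u|\le2$ and $V\ge1$. Finally, \eqref{bochner} gives $\Delta V\le\theta(V-2)-R|\Hess u|^2$, which implies the last inequality.

(3) By (1), we can write $\eta=u-d_x+C/R$ with $0\le\eta\le2C/R$ on $A$. Almost everywhere $|\nabla u|^2\ge2\langle\nabla u,\nabla d_x\rangle-1$, so
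$$-q\le-2\langle\nabla\eta,\nabla d_x\rangle+8R^{-2}.$$
Let $\chi$ be a $1$-Lipschitz cutoff that equals $1$ on $B_{10}(y)$ and is supported in $B_{20}(y)$. The inequality $\Delta d_x\le C/R$ also holds distributionally, and $\chi\eta\ge0$. Hence
$$-\int\chi\langle\nabla\eta,\nabla d_x\rangle=-\int\langle\nabla(\chi\eta),\nabla d_x\rangle+\int\eta\langle\nabla\chi,\nabla d_x\rangle\le\frac CR\,\mathrm{vol}(B_{20}(y)).$$
Volume doubling completes the proof.
\end{proof}

\subsection{The new distance}

Let $0<\beta\le1/(8n)$ be a number to be fixed later. The constants $C$ below do not depend on $\beta$. On $B_{2R}(x)$ define
$$w=\beta\log V\ge0,\qquad\psi=u+w,\qquad g'=e^{2\psi}g .$$
Let $K=\bar B_{R/4}(x)$, let $L$ be the $g'$-distance to $K$, and set
$$h=\log(e^{R/4}+L).$$

\begin{proof}[Proof of Proposition \ref{smooth} (1) and (2)]
On $K$ we have $h=R/4$. Outside $K$ we have $\psi\ge d_x-1$, and so $L\ge e^{-1}(e^{d_x}-e^{R/4})$. Thus
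\begin{equation}\label{lower}
h\ge d_x-1\quad\text{on }B_{2R}(x).
\end{equation}

Let $R/5\le d_x(y)\le7R/4$ and $r\le10$. Since $|\nabla L|\le e^uV^\beta$, Jensen's inequality, volume comparison and Lemma \ref{estimates} give
$$\av_{B_r(y)}|\nabla L|\le Ce^{d_x(y)}\big(\av_{B_r(y)}V\big)^\beta\le Ce^{d_x(y)}r^{-n\beta}\le Ce^{d_x(y)}r^{-1/2}.$$
The weak $L^1$ Poincar\'e inequality, which follows from the segment inequality \cite{CC96}, bounds the mean oscillation of $L$ on $B_{r/2}(y)$ by $Ce^{d_x(y)}r^{1/2}$. Summing over dyadic radii, we obtain
$$|L(y)-L(y')|\le Ce^{d_x(y)}d(y,y')^{1/2}$$
for $y,y'\in B_{3R/2}(x)$ with $d(y,y')\le1$. Together with \eqref{lower}, this proves (2). Summing the same estimate in unit steps along a minimal geodesic from $x$ gives $L\le Ce^{d_x}$, which proves (1).
\end{proof}

\subsection{Geodesics do not turn back}

\begin{proof}[Proof of Proposition \ref{smooth} (3)]
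Put $B=B_{R/2}(x)$ and $\ell_a=e^a-e^{R/4}$. By (1) and \eqref{lower}, $U_a=\{L<\ell_a\}$ contains $B$ and is relatively compact in $B_{3R/2}(x)$. It is connected because $K$ is.

Call a path in $U_a$ with endpoints in $K$ \emph{essential} if it is not homotopic in $U_a$, with fixed endpoints, to a path in $B$. Suppose that (3) fails. Then there is an essential loop at $x$, which we may take to be piecewise smooth.

\emph{Step 1: a shortest essential path.} Subdivide the loop finely and join the division points to $K$ by $g'$-shortest paths. The loop is then homotopic to a product of paths with endpoints in $K$ and $g'$-length less than $2\ell_a$. One of these is essential. So the infimum $2\ell$ of the $g'$-lengths of essential paths satisfies $\ell<\ell_a$.

A minimizing sequence eventually stays in a compact set $\{L\le\ell'\}$ with $\ell'<\ell_a$. A subsequence converges uniformly to a path $\gamma$. This path is essential, because $B$ is a neighborhood of $K$. Since $\gamma$ is shortest in its homotopy class in the open set $U_a$, it is a $g'$-geodesic with nonnegative second variation.

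Let $m$ be its $g'$-midpoint. As in the halfway lemma of \cite{Sormani}, $L(m)=\ell$. Otherwise a shorter path from $m$ to $K$ would split $\gamma$, up to homotopy, into two shorter paths with endpoints in $K$, and one of them would be essential. Hence both halves of $\gamma$ realize the distance to $K$.

\emph{Step 2: $u$ drops on both sides of $m$.} By (1) and Lemma \ref{estimates}, there is $C_1(n)>0$ with $|h-u|\le C_1$ on $\{R/4\le d_x<3R/2\}$. Put $T=(2C_1+1)e^{C_1}$. Parametrize $\gamma$ by $g$-arclength with $\gamma(0)=m$.

The path $\gamma$ leaves $B$, and $h\circ\gamma$ is largest at $m$. Thus $R/2-C\le d_x(m)\le5R/4+1$. In particular, $\gamma$ is defined on $[-T-1,T+1]$ and stays there in $\{R/4<d_x<3R/2\}$. On this interval $h\circ\gamma$ decreases with $|s|$ at the rate
$$e^{\psi-h}\ge e^{w-C_1}\ge e^{-C_1}.$$
By the choice of $T$, it follows that
\begin{equation}\label{drop}
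u(\gamma(T))+u(\gamma(-T))-2u(m)\le-2 .
\end{equation}
It also follows that
\begin{equation}\label{somewhere}
\int_0^1e^{w-C_1}ds\le h(m)-h(\gamma(1))\le2C_1+2 .
\end{equation}

\emph{Step 3: $u$ is almost convex along $\gamma$.} By Lemma \ref{estimates}, along $\gamma|_{[-T-1,T+1]}$,
$$-\Delta\psi\ge-2+\frac{\beta R}V|\Hess u|^2+\frac1\beta|\nabla w|^2,\qquad\psi_s^2\le8+2|\nabla w|^2 .$$
Apply Lemma \ref{stability} with a $1$-Lipschitz cutoff $\zeta$ that equals $1$ on $[-T,T]$ and vanishes outside $[-T-1,T+1]$. Since $4n\le1/(2\beta)$, the term $|\nabla w|^2$ on the right can be absorbed. We get
\begin{equation}\label{key}
\int_{-T}^T\Big(\frac{\beta R}V|\Hess u|^2+\frac1{2\beta}|\nabla w|^2\Big)ds\le C .
\end{equation}
By \eqref{somewhere}, $w\le C$ at some point of $\gamma([0,1])$. By \eqref{key}, $w\le C$ on all of $\gamma([-T,T])$; that is, $V\le e^{C/\beta}$ there. Using \eqref{key} once more,
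$$\int_{-T}^T|\nabla w|^2ds\le C\beta,\qquad\int_{-T}^T|\Hess u|^2ds\le\frac{Ce^{C/\beta}}{\beta R}.$$

The geodesic equation gives
\begin{align*}
(u\circ\gamma)''&=\Hess u(\dot\gamma,\dot\gamma)+|(\nabla u)^\perp|^2+\langle(\nabla u)^\perp,(\nabla w)^\perp\rangle\\
&\ge-|\Hess u|-\tfrac14|\nabla w|^2 .
\end{align*}
The left side of \eqref{drop} equals $\int_{-T}^T(T-|s|)(u\circ\gamma)''ds$. It is therefore at least
$$-C\beta-C\Big(\frac{e^{C/\beta}}{\beta R}\Big)^{1/2}.$$
Fix $\beta=\beta(n)$ small and then $R_0(n)$ large, so that this number exceeds $-2$. This contradicts \eqref{drop}.
\end{proof}

\section{Simply connected neighborhoods}

\begin{lem}\label{shrink}
Assume \eqref{H}. Let $x\in B_4(p)$ be polar and let $0<\epsilon<1/4$. For all small $t$ there is a connected open set $W_t$ with $B_t(x)\subset W_t\subset B_{(1+\epsilon)t}(x)$, such that every loop in $W_t$ is freely homotopic in $W_t$ to a loop in $B_{2t/3}(x)$.
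\end{lem}

\begin{proof}
Fix $R\ge\max\{R_0,2C_0/\epsilon\}$ and choose $x_i\in M_i$ converging to $x$. Multiply all distances by $R/t$.

If $t$ is small enough, then for each $y\in B_{2R+1}(x)$ there is $z\in X$ with
$$|d(y,z)-3R/2|\le1,\qquad d(x,y)+d(y,z)-d(x,z)\le1/(2R).$$
Indeed, points $y$ violating this along a sequence $t\to0$ would subconverge to a point of a tangent cone that lies on no ray from the base point. Hence, for fixed small $t$ and all large $i$, Proposition \ref{smooth} applies to $(M_i,x_i)$ and gives functions $h_i$. By (1) and (2) of the proposition, a subsequence converges uniformly to a continuous function $h$ on $\bar B_{7R/5}(x)$.

Let $a=R+C_0$ and $W=\{h<a\}$. Then $B_R(x)\subset W\subset B_{R+2C_0}(x)$, and $W$ is open. Let $W_t$ be its component containing $x$.

Given a loop $c$ in $W_t$, choose $a'\in(R,a)$ with $h\circ c<a'$, and choose loops $c_i$ in $M_i$ converging uniformly to $c$. For large $i$, $c_i$ lies in $\{h_i<a'\}$. By (3), it is freely homotopic there to a loop in $B_{R/2}(x_i)$. Lemma \ref{transfer}, with $Z=\{h\le a'\}$, deforms $c$ in $W$ to a loop in $B_{2R/3}(x)$. The homotopy has connected image, so it stays in $W_t$. Scaling back proves the lemma.
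\end{proof}

\begin{proof}[Proof of Theorem \ref{polar}]
We may assume $\epsilon<1/4$. For small $t$ we then have
$$B_{2t/3}(x)\subset W_{2t/3}\subset B_t(x)\subset W_t .$$
Apply Lemma \ref{shrink} repeatedly. For every $k$, any loop in $W_t$ is freely homotopic in $W_t$ to a loop in $B_{(2/3)^kt}(x)$. For large $k$, this loop contracts in $B_t(x)$ by Theorem \ref{wang}. So $U=W_t$ is simply connected, and $t\le\rho(t,x)\le(1+\epsilon)t$.
\end{proof}

\section{Equivariant tangent cones}

We now assume the hypotheses of Theorem \ref{main} and fix $x\in B_4(p)$. We will show that in every blow-up of the limit of local covers, the limit group is generated by a linear subspace of translations and an isotropy group. Wang \cite[Sections 5 and 6]{Wang3} studies splittings of this kind in his work on the local rewinding Reifenberg condition. For Lipschitz and co-Lipschitz actions, see \cite{CNS}. We assume neither condition.

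\subsection{A complete local model}

We use a time change in place of the pseudo-groups of \cite{PanWang}. Let $x_i\to x$ and $r_0=(4-d(p,x))/10$. By \cite{CC96} there are smooth cutoffs $\phi_i:M_i\to[0,1]$ that equal $1$ on $B_{r_0}(x_i)$, are supported in $B_{2r_0}(x_i)$, and satisfy $|\nabla\phi_i|+|\Delta\phi_i|\le C(n,r_0)$.

Let $O_i$ be the component of $\{\phi_i>0\}$ containing $x_i$, with metric $\phi_i^{-2}g_i$ and measure $\phi_i^{-2}\mathrm{vol}_{g_i}$. It is complete because $\phi_i$ is Lipschitz and vanishes on $\partial O_i$. By \eqref{timechange} with $w=-\log\phi_i$, its Bakry-\'Emery curvature has a lower bound $\kappa(n,r_0)$.

Let $y_i$ be a lift of $x_i$ to the universal cover of $B_4(p_i)$. Let $Y_i$ be the component of the preimage of $O_i$ containing $y_i$, and let $\Gamma_i$ be its stabilizer in the deck group. Then $Y_i$ is an $\mathrm{RCD}(\kappa,n+1)$ space and $Y_i/\Gamma_i=O_i$. By \cite{FY}, along a subsequence,
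$$(Y_i,y_i,\Gamma_i)\overset{GH}\longrightarrow(Y,y,G),\qquad(O_i,x_i)\overset{GH}\longrightarrow(Y/G,[y]).$$
The group $G$ is closed in $\mathrm{Isom}(Y)$, so it is a Lie group acting properly. A neighborhood of $[y]$ in $Y/G$ is isometric to a neighborhood of $x$.

The metric is unchanged on $B_{r_0}(y_i)$. This ball has a uniform lower volume bound, by volume comparison along a lift of a minimal geodesic from $p_i$ to $x_i$. Hence the tangent cones $(C,o)$ of $Y$ at $y$ form a compact family $\mathcal T$ of non-collapsing metric cones.

For an isometry $g$ of $Y$, put
$$D_r(g)=r^{-1}\sup_{z\in B_r(y)}d(gz,z).$$
We use the same notation on $(C,o)\in\mathcal T$. An isometry $h$ of $C$ that fixes $o$ commutes with the dilations, so $D_r(h)$ is independent of $r$.

\subsection{Rotations persist to larger scales}

The next lemma is the no small subgroup property of \cite{PanRong}. We include a proof because our cones come from incomplete manifolds.

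\begin{lem}\label{nss}
There is $\eta>0$ such that $\sup_{h\in H}D_1(h)>2\eta$ for every $(C,o)\in\mathcal T$ and every non-trivial subgroup $H$ of $\mathrm{Isom}(C)$.
\end{lem}

\begin{proof}
Otherwise there are $C_j\to C$ in $\mathcal T$ and non-trivial groups $H_j$ whose displacement on $B_1(o_j)$ tends to $0$. Let $z_j\in C_j$ converge to a regular point of $B_{1/2}(o)$. Choose $s_j\to0$ so slowly that $(s_j^{-1}C_j,z_j)\to\mathbb R^n$ and the displacement is at most $s_j/20$.

Some $z_j'\in B_{s_j}(z_j)$ is moved by $H_j$. By repeated halving we find $r_j\le s_j$ such that $H_j$ has displacement at most $r_j/20$ on $B_{r_j}(z_j')$, but more than $r_j/40$ on $B_{r_j/2}(z_j')$. Volume convergence, volume comparison and almost volume rigidity give $(r_j^{-1}C_j,z_j')\to\mathbb R^n$. In the limit we obtain a non-trivial group of Euclidean isometries with displacement at most $1/20$ on the unit ball. No such group exists.
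\end{proof}

\begin{lem}\label{step}
There are an integer $m\ge1$ and $\sigma>0$ with the following property. If $r\le\sigma$ and $g\in G$ satisfy $d(gy,y)\le\sigma r$ and $D_r(g)\ge\eta$, then $D_{2mr}(g^k)\ge\eta$ for some $1\le k\le m$.
\end{lem}

\begin{proof}
We first choose $m$ so that the following holds: whenever an isometry $h$ of some $C\in\mathcal T$ fixes $o$ and has $D_1(h)\ge\eta$, there is $1\le k\le m$ with $D_1(h^k)>2\eta$. If no such $m$ existed, a limit of counterexamples would generate a group violating Lemma \ref{nss}.

Suppose that the lemma fails for this $m$ and a sequence $\sigma_j\to0$, with counterexamples $r_j,g_j$. Along a subsequence, $(r_j^{-1}Y,y)\to(C,o)$ and $g_j\to h$, where $ho=o$ and $D_1(h)\ge\eta$. For some $k\le m$,
$$D_{2mr_j}(g_j^k)\to D_{2m}(h^k)=D_1(h^k)>2\eta,$$
a contradiction.
\end{proof}

Let $\mathfrak p$ be a linear complement to the Lie algebra of the isotropy group $G_y$ in that of $G$. Since the action is proper, $\xi\mapsto\exp(\xi)y$ maps a neighborhood of $0$ in $\mathfrak p$ homeomorphically onto a neighborhood of $y$ in $Gy$. A \emph{translation} of $\mathbb R^k\times C(Z)$ will mean a translation of the first factor times the identity of the second.

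\begin{lem}\label{translation}
Let $r_j\to0$, and let $\xi_j\to0$ in $\mathfrak p$. If $(r_j^{-1}Y,y)\to(C,o)$ and $g_j=\exp\xi_j$ converges to an isometry $h$ of $C$, then $h$ is a translation.
\end{lem}

\begin{proof}
Write $h=\tau h_0$, where $\tau$ is a translation and $h_0$ fixes $o$. Suppose that $h_0\ne1$. By Lemma \ref{nss}, $D_1(h_0^l)>2\eta$ for some $l\ge1$. As $h^l$ and $h_0^l$ differ by a translation, $D_\lambda(h^l)\to D_1(h_0^l)$ when $\lambda\to\infty$. Replace $\xi_j$ by $l\xi_j$ and $r_j$ by $\lambda r_j$ for a large fixed $\lambda$. Then, for large $j$,
$$d(g_jy,y)\le\sigma r_j,\qquad D_{r_j}(g_j)\ge\eta .$$
The triangle inequality gives, for every $N\ge0$,
\begin{equation}\label{slow}
d(g_j^ky,y)\le2^{-N}\sigma\,(2m)^Nr_j\qquad\text{for }0\le k\le m^N .
\end{equation}

Let $N_j$ be the least integer with $r_j':=(2m)^{N_j}r_j>\sigma$. Then $N_j\to\infty$ and $r_j'\le2m\sigma$. By \eqref{slow}, we can apply Lemma \ref{step} $N_j$ times in succession. This gives $k_j\le m^{N_j}$ with $D_{r_j'}(g_j^{k_j})\ge\eta$.

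On the other hand, \eqref{slow} shows that $\max_{0\le k\le k_j}d(\exp(k\xi_j)y,y)\to0$. This forces $k_j\xi_j\to0$. Otherwise, since $\xi_j\to0$, suitable multiples $k\xi_j$ with $k\le k_j$ would subconverge to an arbitrarily small non-zero $\xi\in\mathfrak p$ with $\exp(\xi)y=y$. Hence $g_j^{k_j}\to1$ in $G$. This contradicts $D_{r_j'}(g_j^{k_j})\ge\eta$, because $\sigma<r_j'\le2m\sigma$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{cone} and \ref{main}]
Every tangent cone at $x$ has the form $C/H$, where $(r_j^{-1}Y,y,G)\to(C,o,H)$ and $C=\mathbb R^k\times C(Z)$. Let $E\subset\mathbb R^k$ be the closed group of translations in $H$.

Any $h\in H$ is a limit of elements $\exp(\xi_j)g_j'$, with $\xi_j\to0$ in $\mathfrak p$ and $g_j'\in G_y$. Along a subsequence both factors converge. By Lemma \ref{translation}, $\exp\xi_j$ converges to some $\tau\in E$. Thus $H=EH_o$, and $\tau=h$ when $h\in E$.

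We claim that $s_j=d(\exp(\xi_j/2)y,y)$ is $O(r_j)$. If not, rescale by $s_j^{-1}$ along a subsequence with $s_j/r_j\to\infty$. By Lemma \ref{translation}, $\exp(\xi_j/2)$ subconverges to a translation of length $1$ whose square fixes the base point, which is absurd.

So, at scale $r_j$, the elements $\exp(\xi_j/2)$ subconverge to a translation in $H$ with square $\tau$. Hence the closed group $E$ is closed under halving, and is a linear subspace. The group $H_o$ normalizes $E$. Therefore
$$C/H=\big(E^\perp\times C(Z)\big)/H_o .$$
This is the quotient of a metric cone by a compact group fixing the vertex, so it is a metric cone. It is not a point, because $X$ is not. This proves Theorem \ref{cone}. Theorem \ref{main} now follows from Theorem \ref{polar}.
\end{proof}

\section{Proof of Theorem \ref{example}}

Inserting topology with the help of a collapsing $S^2$-fiber is an idea of Hupp, Naber and Wang \cite{HNW}; see also \cite{Zhou}. Here we insert two pieces joined by a cone. The inner piece creates a loop, and the cone keeps this loop non-contractible over an arbitrarily long range of scales.

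\subsection{Weighted manifolds}

We call a weighted manifold $(N,g,\varphi)$ \emph{positive} if
$$\Ric_\varphi:=\Ric-\Hess\varphi-d\varphi^2>0 .$$
This tensor does not change when we scale $g$ or add a constant to $\varphi$. We need a weighted form of Perelman's gluing lemma \cite{Perelman}; compare \cite{RT}.

\begin{lem}\label{glue}
Glue two positive manifolds along compact boundaries by an isometry that matches the weights. With respect to the outer normals, let $S$ be the sum of the second fundamental forms, and let $b$ be the sum of the normal derivatives of the weights. If $S>0$ and $\mathrm{tr}\,S+b>0$, then the union can be smoothed near the seam so that it is positive.
\end{lem}

\begin{proof}
Write the metric as $dt^2+g_t$ near the seam. Convolve $g_t$ and $\varphi$ in $t$ with $\chi_\delta(t)=\delta^{-1}\chi(t/\delta)$, where the mollifier $\chi$ is positive exactly on $(-1,1)$. Second $t$-derivatives enter $\Ric_\varphi$ only through $-\frac12g_t''-(\frac12\mathrm{tr}\,g_t''+\varphi'')dt^2$. So the new tensor is
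$$\chi_\delta(t)\big(S+(\mathrm{tr}\,S+b+o(1))\,dt^2\big)$$
plus a uniformly bounded remainder.

If $\tau>0$ is small, then for $|t|\ge(1-\tau)\delta$ and small $\delta$ the remainder is close to the original positive tensor on that side. With this $\tau$ fixed, the displayed term dominates on $|t|\le(1-\tau)\delta$ as $\delta\to0$. Away from $t=0$ the convolutions converge in $C^2$, so they can be joined to the original data by a fixed cutoff.
\end{proof}

Let $(Z,k)$ be a closed $3$-manifold. The cone $dr^2+r^2k$ with weight $\alpha\log r$ has
\begin{equation}\label{conric}
\Ric_\varphi=\alpha(1-\alpha)r^{-2}dr^2+\Ric_k-(2+\alpha)k .
\end{equation}
Call $(k,\alpha)$ \emph{admissible} if this is positive. For a spherical space form $Z$, the \emph{standard cone} is the one with $\alpha=1/2$ and $k$ of constant curvature $4$. It is admissible.

As in \cite{CN}, we may let the cross-section vary slowly. Let $(k_s,\alpha_s)$, $s\in\mathbb R$, be a smooth admissible path that is constant near $\pm\infty$. Consider $dr^2+r^2k_s$ with $d\varphi/dr=\alpha_s/r$, where $s=\delta\log r$. After rescaling, each annulus $\{r_1\le r\le2r_1\}$ is $O(\delta)$-close in $C^2$ to an annulus in one of the cones of the path. So the result is positive for small $\delta$. By scaling the cross-sections down, we see that any two admissible cones can be joined in this way, provided that their cross-sections are connected through metrics with $\Ric>0$.

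\begin{lem}\label{outer}
Let $D$ be a compact $4$-orbifold with $\Ric>0$ and smooth totally geodesic boundary. Suppose that the boundary metric is connected to a round metric through metrics with $\Ric>0$. Then $D\cup(\partial D\times[0,\infty))$ has a positive structure that is a standard cone outside a compact set.
\end{lem}

\begin{proof}
A small conformal change near $\partial D$, trivial on $\partial D$, makes the boundary strictly convex and keeps $\Ric>0$. Give $D$ a constant weight. For large $r_1$, the pair $(r_1^{-2}g|_{\partial D},1/2)$ is admissible. On the boundary of the part $\{r\ge r_1\}$ of its cone, the second fundamental form and the derivative of the weight are $O(1/r_1)$. Attach this part to $D$ by Lemma \ref{glue}. Then deform the end slowly to the standard cone.
\end{proof}

\begin{lem}\label{inner}
Let $z$ be a smooth point or an isolated orbifold point of a positive $4$-orbifold. By a change in an arbitrarily small punctured ball about $z$, we can keep positivity and make a punctured neighborhood of $z$ a standard cone.
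\end{lem}

\begin{proof}
Let $r=d(z,\cdot)$. Let $\chi$ be a cutoff that equals $1$ near $z$ and is supported in the ball, whose radius we take to be less than $1$. Replace $(g,\varphi)$ by
\begin{equation}\label{tip}
(r^{-2\delta\chi}g,\ \varphi+\delta\chi\log r).
\end{equation}
If $g$ is flat, $\varphi=0$ and $\chi=1$, this is the cone with $k=(1-\delta)^2g_{S^3}$ and $\alpha=\delta/(1-\delta)$. By \eqref{conric}, its tensor is at least $\frac12\delta r^{-2}g$ for small $\delta$.

In general, use \eqref{confric} and $\Hess r=r^{-1}(g-dr^2)+O(r)$. Where $\chi=1$, the change in $\Ric_\varphi$ is the flat expression plus $O(\delta/r)$; this error includes the cross terms with $d\varphi$. So the change is at least $\delta(\frac12r^{-2}-Cr^{-1})g\ge-C'\delta g$, with constants independent of $\delta$. On the rest of the ball the change is $O(\delta)$. Hence \eqref{tip} is positive for small $\delta$.

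As $r\to0$, the rescaled annuli converge in $C^2$ to those of the admissible cone above. A cutoff on a very small annulus therefore makes the structure exactly conical near $z$ and keeps it positive. Finally, deform this cone slowly to the standard one as $r$ decreases.
\end{proof}

\subsection{Two building blocks}

Let $P=S^3\times S^2_+$, where $S^2_+$ is a round hemisphere with complex coordinate $|\zeta|\le1$. View $S^3$ as the unit quaternions, or as the unit sphere in $\mathbb C^2$.

Let $\mathrm{Pin}(2)$ be generated by the quaternions $e^{\mathbf i\theta}$ and $\mathbf j$. It acts on $S^3$ by left multiplication, and on $S^2_+$ by $e^{\mathbf i\theta}\cdot\zeta=e^{2\mathbf i\theta}\zeta$ and $\mathbf j\cdot\zeta=\bar\zeta$. The action on $P$ is free. The quotient $D_1$ satisfies
$$\pi_1(D_1)=\mathbb Z_2,\qquad\partial D_1=S^3/\langle\mathbf j\rangle .$$

Let $D_2$ be the quotient of $P$ by the circle action
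$$(z_1,z_2,\zeta)\mapsto(e^{\mathbf i\theta}z_1,e^{4\mathbf i\theta}z_2,e^{\mathbf i\theta}\zeta).$$
Then $\partial D_2=S^3$, and $D_2$ has exactly one orbifold point, at $z_1=\zeta=0$. Its link $S^3/\langle\mathbf i\rangle$ is isometric to the round $S^3/\langle\mathbf j\rangle$.

Both quotients satisfy the assumptions of Lemma \ref{outer}. To see this, let $(K_1,K_2)$ be the Killing field of the action; $K_1$ never vanishes. By O'Neill's formula the quotients have nonnegative sectional curvature. For $\Ric>0$ it suffices that each non-zero horizontal vector $(v_1,v_2)$ lies in a horizontal plane of positive curvature. If $v_1\ne0$, add a non-zero vector $(v_1',0)$ with $v_1'\perp v_1,K_1$. If $v_1=0$, add a horizontal vector $(cK_1,v_2')$ with $0\ne v_2'\perp v_2$.

The boundaries are totally geodesic because $\partial P$ is. Their metrics lift to $S^3\times\{1\}$ as
$$g_{S^3}-\frac{(K_1^\flat)^2}{|K_1|^2+\lambda^2},\qquad\lambda=|K_2|\big|_{\partial S^2_+}.$$
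For every $\lambda>0$ this metric has positive curvature, since it is a quotient of $S^3\times S^1$ whose horizontal spaces project isomorphically to $TS^3$. As $\lambda\to\infty$ it tends to the round metric. In the case of $D_1$, the whole family is $\mathbf j$-invariant.

Let $E_1$ be obtained from $D_1$ by Lemma \ref{outer}. Let $E_2$ be obtained from $D_2$ by Lemmas \ref{outer} and \ref{inner}. Thus $E_2$ has a standard conical end over $S^3$, and a standard conical tip that matches the end of $E_1$.

\begin{lem}\label{insert}
Let $N$ be a closed positive $4$-manifold, let $z\in N$, and let $\epsilon>0$. There is $b>0$ such that for every $a\in(0,b)$ we can find\\
(1) a closed positive $4$-manifold $N'$ and a point $z'\in N'$;\\
(2) a $1$-Lipschitz surjection $(N',z')\to(N,z)$ that changes distances by at most $\epsilon$;\\
(3) a loop in $B_a(z')$ that is not contractible in $B_b(z')$.
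\end{lem}

\begin{proof}
Create a standard conical tip at $z$ by Lemma \ref{inner}. Standard cones are scale invariant, up to a constant in the weight. So we can replace a neighborhood of this tip by a small truncated copy of $E_2$. Choose $b$ so that the $3b$-ball about the new tip is an exact cone.

Given $a$, replace a neighborhood of the new tip by a truncated copy of $E_1$, scaled by a very small factor. Call the result $N'$. The part of $N'$ enclosed by the cross-section $r=3b$ is diffeomorphic to the interior of $D_1$. Take a loop generating its fundamental group, and a point $z'$ on the loop. If the factor is small enough, the loop can be taken in $B_a(z')$, and $B_b(z')$ lies in this part. This gives (1) and (3).

For (2), take $r_1$ so small that \eqref{tip} multiplies lengths by at least $10$ on $B_{2r_1}(z)$, and make all later changes inside $B_{r_1}(z)$. Send the inner region to $z$, stretch the annulus $\{r_1\le r\le2r_1\}$ radially onto $\bar B_{2r_1}(z)$, and use the identity elsewhere. This map is $1$-Lipschitz, because \eqref{tip} does not decrease lengths. The spaces $N$ and $N'$ agree outside regions whose diameters can be made arbitrarily small, independently of $a$. This bounds the change in distances.
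\end{proof}

\subsection{The limit space}

\begin{proof}[Proof of Theorem \ref{example}]
We may assume that $\omega$ is nondecreasing. Let $N_{-1}=N_0=S^4$, with zero weight and any base points. For $j\ge1$, obtain $(N_j,z_j)$ from $(N_{j-2},z_{j-2})$ by Lemma \ref{insert}, with parameters $\epsilon_j,b_j,a_j$. Denote the loop by $c_j$.

The number $b_{j+1}$ depends only on $(N_{j-1},z_{j-1})$ and $\epsilon_{j+1}$. So we can make the choices in the order $b_1,b_2,a_1,b_3,a_2,\dots$. We require
$$a_j<b_j/10,\qquad a_{j+1}<a_j/2,\qquad\omega(3a_j)\le b_{j+1}.$$
We also require $\epsilon_{j+2}\le\epsilon_j/2$, and that $100\epsilon_{j+2}$ is less than both $a_j$ and the injectivity radius of $N_j$.

The odd and the even sequences converge in the Gromov-Hausdorff sense to compact length spaces $(X',x')$ and $(X'',x'')$. Let $X=X'\times X''$ and $x=(x',x'')$. The factor with the parity of $j$ maps onto $(N_j,z_j)$ by a pointed $1$-Lipschitz map $F_j$ that changes distances by at most $2\epsilon_{j+2}$.

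Lift the points of a fine subdivision of $c_j$ to this factor, and join them by minimal geodesics. We get a loop in the $3a_j$-ball about the base point. Its image under $F_j$ is homotopic to $c_j$ in $B_{b_j}(z_j)$. Regarded as a loop in $B_{3a_j}(x)\subset X$, it does not contract in $B_{b_j}(x)$, since a contraction would project to one in $B_{b_j}(z_j)$. Hence for $3a_j\le t\le3a_{j-1}$,
$$\rho(t,x)\ge b_j\ge\omega(3a_{j-1})\ge\omega(t).$$
These intervals cover all small $t$.

It remains to approximate $X$. On $N_{2j-1}\times N_{2j}$, let $g$ be the product metric and let $\varphi=\varphi_{2j-1}+\varphi_{2j}$ be the sum of the weights. Since $\frac12d\varphi^2\le d\varphi_{2j-1}^2+d\varphi_{2j}^2$, we have
$$\Ric-\Hess\varphi-\tfrac12d\varphi^2>0 .$$
This is the Ricci tensor, in the base directions, of the warped product $g+\delta_j^2e^{\varphi}g_{S^2}$. The mixed terms vanish, and the Ricci curvature in the fiber directions is positive for small $\delta_j$. If $\delta_j\to0$ fast enough, these closed $10$-manifolds have $\Ric>0$ and converge to $X$.
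\end{proof}

\end{document}
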